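\documentclass{amsproc}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Mir}{\widehat{\nu}_{\mathrm{Mir}}}
\newcommand{\Ha}{H_{\mathrm{abs}}}
\newcommand{\Hr}{H_{\mathrm{rel}}}
\newcommand{\Qper}{\mathcal{Q}_{\mathrm{per}}}
\newcommand{\Qmin}{\mathcal{Q}_{\mathrm{min}}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
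\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\head}[1]{\medskip\textit{#1}}

\begin{document}

\title[Equidistribution of twist tori]{Equidistribution of twist tori on moduli spaces of hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Prescribe the hyperbolic length of every component of a simple closed multi-curve on a closed or punctured surface. We show that, as the length vector is dilated, the resulting level sets equidistribute with respect to the Mirzakhani measure, unless some complementary pair of pants has one boundary length equal to the sum of the other two. The lengths are not averaged and no dilation factors are excluded. In particular, Mirzakhani's twist torus conjecture holds for closed surfaces. For punctured surfaces the twist tori always converge, and we determine when their limit is the expected one. The proof combines a convexity property of entropy with the harmonicity of the Hodge metric.
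\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a cusped hyperbolic surface of finite area, closed horocycles equidistribute in the unit tangent bundle as their length tends to infinity \cite{Sar81}. One way to see this, going back to Margulis, is to thicken the horocycle and use the mixing of the geodesic flow. This argument requires the expanding object to be an open piece of an unstable leaf.

Mirzakhani \cite{Mir07} found a counterpart of this phenomenon on moduli spaces of hyperbolic surfaces, with the level sets of the length of a simple closed curve in the role of horocycles. Arana-Herrera \cite{AH21} and Liu \cite{Liu19} extended her theorem to multi-curves. In their results the vector of lengths of the components is averaged over a region of codimension at most one. If one prescribes instead the length of every curve of a pants decomposition, what remains is a \textit{twist torus}, whose dimension is about half that of a horosphere. Mirzakhani conjectured that the twist tori with all lengths equal to $L$ still equidistribute as $L\to\infty$. See \cite[Problem 13.2]{Wri19}, and \cite[Question 1.13]{AH21}, where punctures are allowed.

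The strongest previous result is due to Calderon and Farre \cite{CF24b}. For closed surfaces they proved the conjecture with $\log L$ restricted to the complement of a set of density zero. They also discovered that special length vectors lead to singular limits. Their exceptional set comes, through work of Forni \cite{For21}, from the time average in the equidistribution theorem of Eskin, Mirzakhani, and Mohammadi \cite{EM18,EMM15}. Chaika and Khalil \cite{CK25} later obtained density and full support statements, valid for all large times, for certain flat twist tori containing Veech surfaces.

In this paper we remove the exceptional set, allow punctures, and treat arbitrary multi-curves.

\head{Main results.} Let $S_{g,n}$ be a connected oriented surface of genus $g$ with $n$ punctures, and assume that $N:=3g-3+n\geq 2$. (When $N=1$ the level sets below are horospheres, and \cite{AH21} applies.) Mapping classes fix each puncture. We write $\cM_{g,n}$ for the moduli space, $\widehat\mu_{\mathrm{wp}}$ for its Weil--Petersson measure, and $P^1\cM_{g,n}$ for the bundle of unit length measured geodesic laminations over it. The Mirzakhani measure $\Mir$ on this bundle has finite mass $b_{g,n}$. It projects to $B(X)\,d\widehat\mu_{\mathrm{wp}}(X)$, where $B(X)$ is the Thurston measure of the set of laminations of length at most one on $X$. Limits of measures are taken in the weak-$\star$ topology.

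Let $\gamma=(\gamma_1,\dots,\gamma_k)$ be an ordered simple closed multi-curve and let $\bL=(\ell_1,\dots,\ell_k)\in(\R_{>0})^k$. Complete $\gamma$ to a pants decomposition. In the corresponding Fenchel--Nielsen coordinates on Teichm\"uller space, the level set $\{\ell_{\gamma_i}=\ell_i,\ i\leq k\}$ carries the conditional Weil--Petersson measure
\[
d\tau_1\cdots d\tau_N\, d\ell_{k+1}\cdots d\ell_N .
\]
Its quotient by the stabilizer of $\gamma$ has finite mass, and we normalize this mass to one. Given non-zero weights $\ba\in(\R_{\geq0})^k$, let $\widehat\nu_{\gamma,\ba}^{\bL}$ be the image of this probability measure in $P^1\cM_{g,n}$ under
\[
X\mapsto \Big(X,\ \frac{a_1\gamma_1+\dots+a_k\gamma_k}{\ba\cdot\bL}\Big).
\]
Let $\widehat\mu_\gamma^{\bL}$ be its projection to $\cM_{g,n}$.

Regard punctures as boundary components of length zero. A pair of pants is \textit{degenerate} if one of its three boundary lengths is the sum of the other two. The vector $\bL$ is \textit{degenerate} if some component of $S_{g,n}\setminus\gamma$ is a degenerate pair of pants. Degenerate vectors lie in finitely many linear hyperplanes.

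\begin{theorem}\label{theo:main}
If $\bL$ is not degenerate, then
\[
\lim_{L\to\infty}\widehat\nu_{\gamma,\ba}^{L\cdot\bL}=\frac{\Mir}{b_{g,n}},
\]
and the convergence is locally uniform in $\bL$. If $\bL$ is degenerate, every limit point is a probability measure singular with respect to $\Mir$.
\end{theorem}

The horoball and horosphere measures of \cite[Theorems 1.1 and 1.3]{AH21} are averages of these measures over $\bL$. Theorem \ref{theo:main} says that the conclusions of those theorems hold without the averaging. We use the first of them to identify the limit, so we do not give a new proof of it. Projecting to moduli space, we obtain Mirzakhani's conjecture.

\begin{corollary}\label{cor:conj}
For every pants decomposition $\cP$ of a closed surface of genus $g\geq2$,
\[
\lim_{L\to\infty}\widehat\mu_\cP^{(L,\dots,L)}=\frac{B(X)\,d\widehat\mu_{\mathrm{wp}}(X)}{b_{g,0}}.
\]
\end{corollary}

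For pants decompositions the limit exists in the degenerate case as well. In particular, the exceptional set in \cite[Theorem 1.1]{CF24b} can always be taken to be empty.

\begin{theorem}\label{theo:pants}
Let $\cP$ be a pants decomposition of $S_{g,n}$ and let $\bL\in(\R_{>0})^N$. As $L\to\infty$, the measures $\widehat\nu_{\cP,\ba}^{L\cdot\bL}$ converge to a probability measure that does not depend on $\ba$. If $\bL$ is not degenerate, the limit is $\Mir/b_{g,n}$ and the convergence is locally uniform in $\bL$. Otherwise the limit is singular with respect to $\Mir$.
\end{theorem}

A pair of pants with lengths $(L,L,0)$ is degenerate. This turns out to be visible on $\cM_{g,n}$ itself, and leads to the following complete answer to \cite[Question 1.13]{AH21}.

\begin{theorem}\label{theo:cusps}
The measures $\widehat\mu_\cP^{(L,\dots,L)}$ converge as $L\to\infty$. Their limit equals $B(X)\,d\widehat\mu_{\mathrm{wp}}(X)/b_{g,n}$ if and only if no pair of pants of $\cP$ contains exactly one puncture.
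\end{theorem}

\head{From flat to hyperbolic twist tori.} Like Calderon and Farre, we work with flat surfaces. Given $\cP$, $\bL$, and heights $\bh\in(\R_{>0})^N$ with $\bh\cdot\bL=1$, the \textit{flat twist torus} $\TT=\TT(\bL,\bh)$ consists of the quadratic differentials made of horizontal cylinders with core curves $\cP$, circumferences $\bL$, and heights $\bh$; see \S2. It carries a Lebesgue probability measure $\tau_\TT$ and lies in the unit area locus $\cQ^1$ of a component of a stratum. Let $\mu_\cQ$ be the Masur--Veech probability measure on $\cQ^1$, and let
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
\]

\begin{theorem}\label{theo:flat}
Let $\TT_j$ and $\TT$ be flat twist tori of pants decompositions contained in $\cQ^1$, with $\tau_{\TT_j}\to\tau_\TT$. Then $(g_{t_j})_*\tau_{\TT_j}\to\mu_\cQ$ for every sequence $t_j\to\infty$.
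\end{theorem}

Let $\Qper\subseteq\cQ^1$ be the union of all such tori in $\cQ^1$. Let $\Qmin\subseteq\cQ^1$ be the set of surfaces without horizontal saddle connections, which has full measure. The next statement is a version of Mirzakhani's conjugacy \cite{Mir08a}. For closed surfaces one could use \cite[Theorem B]{CF24a} in its place. We give a direct proof which allows punctures.

\begin{proposition}\label{prop:transfer}
Suppose that $\Qper\neq\emptyset$. There is a Borel map $\cX\colon\Qper\cup\Qmin\to P^1\cM_{g,n}$, whose lamination coordinate is the horizontal foliation, such that:
\begin{enumerate}
\item $\cX_*\tau_{\TT(\bL,\bh)}=\widehat\nu^{\bL}_{\cP,\bh}$ for every flat twist torus in $\cQ^1$;
\item $\cX$ is continuous at every point of $\Qmin$.
\end{enumerate}
\end{proposition}

These two results imply Theorem \ref{theo:pants}, as we now check.

\begin{proof}[Proof of Theorem \ref{theo:pants}]
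Assume first that all weights are positive, and put $\bh=\ba/(\ba\cdot\bL)$. Since $g_t\TT(\bL,\bh)=\TT(e^t\bL,e^{-t}\bh)$, we have
\[
\widehat\nu_{\cP,\ba}^{e^t\bL}=\cX_*(g_t)_*\tau_{\TT(\bL,\bh)}.
\]
By Theorem \ref{theo:flat} and the continuous mapping theorem, these measures converge to $\cX_*\mu_\cQ$. The component $\cQ$ depends only on $\cP$ and $\bL$. If $\bL$ is not degenerate, then $\cQ$ is the principal stratum, which is connected, and the torus depends continuously on $\bL$. This gives the local uniformity.

For general $\ba$, record on each surface of the torus the unit length laminations $\lambda$ and $\lambda'$ given by $\ba$ and $\ba+(1,\dots,1)$. The laws of $(X,\lambda,\lambda')$ are tight. Under any limit point, $i(\lambda,\lambda')=0$ and $(X,\lambda')$ has law $\cX_*\mu_\cQ$. Thus $\lambda'$ is almost surely filling and uniquely ergodic \cite{Mas82,Vee82}, so $\lambda=\lambda'$. Hence the limit is again $\cX_*\mu_\cQ$.

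Let $\cQ_0$ be the principal stratum. The normalized horoball measures of $\cP$ in \cite[Theorem 1.1]{AH21} are averages of $\widehat\nu_{\cP,\ba}^{L\cdot\bL}$ against a fixed probability density in $\bL$, and that theorem says they converge to $\Mir/b_{g,n}$. Dominated convergence gives $\cX_*\mu_{\cQ_0}=\Mir/b_{g,n}$.

Finally, for $q\in\Qmin$ the complementary regions of the horizontal lamination record the orders of the singularities of $q$. If $\bL$ is degenerate, then $\cQ$ is not principal, so $\cX_*\mu_\cQ$ and $\cX_*\mu_{\cQ_0}$ are mutually singular.
\end{proof}

\head{Sketch of the proof of Theorem \ref{theo:flat}.} We show that $(g_t)_*\tau_\TT$ has almost full dimension at a fixed small scale for \textit{every} large $t$. The spectral gap then yields equidistribution. Dimension is measured by entropy, averaged over the scales $e^{-r}$ with $0\leq r\leq R$. In a period chart, moving a measure by a matrix amounts to changing the Euclidean metric used to compute its entropy. Three facts then drive the argument.
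\begin{enumerate}
\item Up to an error $O(1/R)$, averaged entropy is a convex function on the symmetric space of Euclidean metrics. Its Hessian is the squared norm of a commutator.
\item Along a Teichm\"uller disk, the Hodge metric is a harmonic map to this symmetric space. Averaged entropy is therefore almost subharmonic on the disk.
\item The measure is smooth in the twist directions, and these generate the whole tangent space under the derivative of the Hodge metric. This forces entropy to grow at a rate proportional to the missing dimension.
\end{enumerate}

The scheme of first raising dimension and then using a spectral gap is that of \cite{BFLM11,LMW22,BH24}; see also \cite{BZ26}. Fact (1) takes the place of the projection and multislicing theorems used there. The last step is an argument of Venkatesh \cite{Ven10}. Averaging entropy over scales is a technique of Hochman and Shmerkin \cite{HS12}, and subharmonicity on Teichm\"uller disks goes back to Kontsevich and Forni \cite{For02}.

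\head{Remaining questions.} We obtain no rate of convergence. The method also needs twist directions beyond the horocycle direction, so it does not settle Forni's conjecture \cite[Conjecture 1.4]{For21} on expanding horocycle arcs.

\begin{question}
Does Corollary \ref{cor:conj} hold with a power saving error term?
\end{question}

\head{Organization of the paper.} Section 2 collects the facts we need about strata and entropy. Theorem \ref{theo:flat} is proved in \S3. Proposition \ref{prop:transfer} and Theorems \ref{theo:main} and \ref{theo:cusps} are proved in \S4.

\section{Background material}

\textit{Strata and period coordinates.} Let $\cQ$ be a component of a stratum of quadratic differentials on $S_{g,n}$ with at worst simple poles at the punctures. Punctures count as singularities even when they are regular points. Let $\widehat S$ be the orientation double cover, which may be disconnected, and let $\widehat Z$ be the preimage of the singularities. Let $H$ and $\Ha$ be the anti-invariant parts of $H^1(\widehat S,\widehat Z;\R)$ and $H^1(\widehat S;\R)$. The natural surjection $p\colon H\to\Ha$ has kernel $\Hr$. The space $\Ha$ is symplectic and carries the Hodge norm. Monodromy acts on $\Hr$ through a finite group, so $\Hr$ carries a locally constant Euclidean norm.

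Periods give linear charts for $\cQ$ with values in
\[
V:=H\otimes\R^2,\qquad d:=\dim V .
\]
A surface has coordinates $x=\Re x\otimes e_1+\Im x\otimes e_2$, and $\mathrm{SL}(2,\R)$ acts on the second factor. We extend functions on $\cQ^1$ to $\cQ$ by scale invariance, and identify invariant subsets of $\cQ^1$ with their cones.

The Avila--Gou\"ezel--Yoccoz norm \cite{AGY06} is $\|v\|_x=\sup_\sigma|v(\sigma)|/|x(\sigma)|$, where $\sigma$ ranges over saddle connections. It is continuous in $x$ and invariant under scaling. Write $\|pv\|_x$ for the quotient norm, and for $0<\epsilon\leq 1$ put
\[
\|v\|_{x,\epsilon}:=\max\{\epsilon\|v\|_x,\ \|pv\|_x\}.
\]
Let $U(x,\rho)$ be the ball of radius $\rho$ for the associated path metric on $\cQ$. From the definition, a matrix $\mathsf g\in\mathrm{SL}(2,\R)$ is $\|\mathsf g\|^2$-Lipschitz for this metric, for every $\epsilon$.

\head{Dynamics on strata.} Results stated for abelian differentials apply to $\cQ$ in the usual way, by passing to finite covers. Call a set $\cN\subseteq\cQ^1$ \textit{exceptional} if it is a finite union of proper affine invariant submanifolds. The locus of surfaces with non-generic automorphisms is exceptional \cite[Theorem 2.2]{EMM15}, and $\cQ$ is a manifold away from it. In a chart, an exceptional set lies in finitely many subspaces $W\otimes\R^2$ with $W\subsetneq H$, and $p(W)$ is symplectic by \cite{AEM17}.

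\begin{theorem}[Eskin--Mirzakhani--Mohammadi]\label{theo:emm}
\ \begin{enumerate}
\item For every non-zero $\varphi\in C_c(\cQ^1)$ with $\varphi\geq0$ there is an exceptional set $\cN$ with the following property. If $K\subseteq\cQ^1\setminus\cN$ is compact and $T$ is large enough, then every $x\in K$ satisfies
\begin{equation}\label{eq:visit}
\int_0^T\!\!\int_0^1\varphi(g_tu_sx)\,ds\,dt\geq\frac T2\int\varphi\,d\mu_\cQ .
\end{equation}
\item Let $\cN$ be exceptional, let $K_0\subseteq\cQ^1\setminus\cN$ be compact, and let $\delta>0$. There is a compact set $K\subseteq\cQ^1\setminus\cN$ such that
\[
\mathrm{Leb}\{s\in[0,1] : g_tu_sx\notin K\}\leq\delta\qquad\text{for all }x\in K_0,\ t\geq0.
\]
\end{enumerate}
\end{theorem}

Part (1) follows from \cite[Theorem 2.11]{EMM15}. Part (2) follows from Markov's inequality applied to the functions of \cite[Proposition 2.13]{EMM15}. That proposition concerns circle averages, but for $s\in[0,1]$ and $t\geq0$ the matrix $g_tu_s$ equals $g_tr_\theta$ times a bounded factor on the left, where $r_\theta$ is the rotation with $\tan\theta=-s$.

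The spectral gap of \cite{AG13} and Ratner's estimates \cite{Rat87} give the following.

\begin{theorem}\label{theo:mixing}
There is $\kappa\in(0,1)$ such that, for every $\phi\in C_c^\infty(\cQ^1)$,
\[
\int\phi\cdot(\phi\circ u_s)\,d\mu_\cQ=\Big(\int\phi\,d\mu_\cQ\Big)^2+O_\phi\big((1+|s|)^{-\kappa}\big).
\]
\end{theorem}

\head{Flat twist tori.} A pair of pants with boundary lengths $a\geq b\geq c$ determines a metric ribbon graph whose faces have these perimeters. It is a theta graph if $a<b+c$, a dumbbell if $a>b+c$, and a figure eight if $a=b+c$. A loop of length zero is collapsed to a vertex, which is the puncture. Thus a non-degenerate pair of pants gives two vertices of odd valence, each a simple zero or a simple pole. A degenerate one gives a single vertex of even valence, a double zero or a regular marked point.

Joining these graphs by cylinders with circumferences $\bL$, heights $\bh$, and arbitrary twists produces $\TT(\bL,\bh)$. The horocycle flow translates the twists, so it preserves $\tau_\TT$. Near a point $x$, the torus is an open subset of $x+\Lambda\otimes e_1$. The \textit{twist space} $\Lambda\subseteq H$ is spanned by the classes dual to the $N$ core curves.

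Call a subspace $\Lambda\subseteq H$ \textit{admissible at} $x$ if it contains $\Hr$ and $\Im x$, and $p(\Lambda)$ is Lagrangian. In that case we also call
\[
E=\R x+\Lambda\otimes e_1\subseteq V
\]
admissible at $x$. Admissible subspaces form a closed subset of a Grassmannian bundle over $\cQ$. Upper triangular matrices preserve admissibility.

\begin{lemma}[compare \cite{CF24b}]\label{lem:twist}
The twist space is admissible, and $\tau_\TT(\cN)=0$ for every exceptional set $\cN$.
\end{lemma}

\begin{proof}
The twist space contains $\Im x$ and has dimension $N$. Its image $p(\Lambda)$ is isotropic because the core curves are disjoint. Suppose that $e$ of the $2g-2+n$ pairs of pants are degenerate. If the double cover is connected, the Riemann--Hurwitz formula gives $\dim\Ha=2(N-e)$, and $\dim\Hr=e$. Otherwise $e=2g-2+n$, $\dim\Ha=2g$, and $\dim\Hr=e-1$. In both cases $\frac12\dim\Ha+\dim\Hr=N$, which forces admissibility.

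If $\TT$ meets $W\otimes\R^2$ in a set of positive measure, then $\Lambda\subseteq W$. A symplectic subspace of $\Ha$ containing a Lagrangian is all of $\Ha$, and $W\supseteq\Hr$. Hence $W=H$.
\end{proof}

\head{Entropy of Gaussian smoothings.} Let $\eta$ be a compactly supported probability measure on $V\cong\R^d$. Let $\rho$ be the density of its convolution with the centered Gaussian of covariance $\Sigma$. Define
\[
\Ent_\eta(\Sigma):=-\int\rho\log\rho,\qquad
\Gamma:=-\nabla^2\log\rho,\qquad
\mathcal I:=\int\Gamma\rho=\int\frac{\nabla\rho\,\nabla\rho^{T}}{\rho}.
\]
For each vector $e$, the Fisher information $e^T\mathcal Ie=\int(\partial_e\rho)^2/\rho$ is convex and homogeneous of degree one in $\rho$. It therefore does not increase under convolution with a probability measure, and $0\leq\mathcal I\leq\Sigma^{-1}$. The following identities are well known; see for instance \cite{PP09}.

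\begin{lemma}\label{lem:deriv}
The derivatives with respect to $\Sigma$ in the direction of a symmetric matrix $A$ are
\[
\partial_A\Ent_\eta=\tfrac12\tr(A\mathcal I),\qquad \partial_A\mathcal I=-\int\Gamma A\Gamma\,\rho.
\]
\end{lemma}

\begin{proof}
We have $\partial_A\rho=\mathcal D\rho$, where $\mathcal D=\frac12\sum A_{kl}\partial_k\partial_l$. Integration by parts gives the first identity. Put $v=\nabla\log\rho$ and $P=vv^T$. Then $\partial_Av=\mathcal Dv-\Gamma Av$, and so
\[
\partial_AP=\mathcal DP-\Gamma A\Gamma+\nabla_{Av}P.
\]
Differentiate $\mathcal I=\int P\rho$ and use $\int P\,\mathcal D\rho=\int\rho\,\mathcal DP$ and $\int\rho\,\nabla_{Av}P=-2\int\rho\,\mathcal DP$. The terms containing $\mathcal DP$ cancel. There are no boundary terms, since $\rho$ has Gaussian decay and the derivatives of $\log\rho$ grow at most polynomially.
\end{proof}

\begin{lemma}\label{lem:balls}
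Let $\mathsf B$ be the unit ball of a Euclidean norm on $V$, and let $\Sigma$ be the covariance of its standard Gaussian. Let $\eta\leq\sigma$ be compactly supported finite measures, with $M=\eta(V)>0$. Then
\[
-\int\log\sigma(y+\mathsf B)\,d\eta(y)=M\Big(\Ent_{\eta/M}(\Sigma)-\tfrac12\log\det\Sigma-\log M\Big)+O(\sigma(V)),
\]
with an implied constant depending only on $d$.
\end{lemma}

\begin{proof}
We may assume that $\Sigma=1$. Tile $V$ by cubes of diameter one, and let $\mathcal C(y)$ be the cube containing $y$. Since $\log u\leq u$,
\[
0\leq\int\log\frac{\sigma(y+\mathsf B)}{\eta(\mathcal C(y))}\,d\eta(y)\leq\sum_{\mathcal C}\sigma(\mathcal C+\mathsf B)=O(\sigma(V)).
\]
Let $Y$ have law $\eta/M$, and let $Y'$ be $Y$ plus an independent standard Gaussian. It remains to see that the Shannon entropy of $\mathcal C(Y)$ is $\Ent_{\eta/M}(1)+O(1)$. Both quantities are within $O(1)$ of the mutual information of $\mathcal C(Y)$ and $Y'$. Indeed, by the second moment bound for entropy, the entropy of $\mathcal C(Y)$ given $Y'$ and the differential entropy of $Y'$ given $\mathcal C(Y)$ are bounded above. They are bounded below by zero and by the entropy of the Gaussian, respectively.
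\end{proof}

\section{Equidistribution of flat twist tori}

\textit{Setting.} Fix $\cQ$, $\TT_j$, and $\TT$ as in Theorem \ref{theo:flat}. In this section $c$ and $C$ denote positive constants that depend only on $\cQ$ and may change from line to line. The parameter $R\geq1$ will be large. Norms of operators on $V$ are Hilbert--Schmidt norms.

\head{Convexity of averaged entropy.} For a compactly supported probability measure $\eta$ on $V$, define
\[
\Psi_\eta(\Sigma):=\frac1R\int_0^R\Ent_\eta(e^{-2r}\Sigma)\,dr,\qquad
\beta_\eta(\Sigma):=\frac{\Ent_\eta(\Sigma)-\Ent_\eta(e^{-2R}\Sigma)}{R}.
\]
The number $\beta_\eta$ is the dimension that $\eta$ lacks between the scales $1$ and $e^{-R}$.

Choose coordinates in which $\Sigma=1$. The geodesics through $\Sigma$ in the symmetric space of positive definite matrices are then $s\mapsto e^{sA}$, with $A$ symmetric. Let $\rho_r$ be the smoothing of $\eta$ with covariance $e^{-2r}$, and put $\Gamma_r=-e^{-2r}\nabla^2\log\rho_r$. For a function $G$ of a matrix, write
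\[
\langle G(\Gamma)\rangle:=\frac1R\int_0^R\!\!\int_V G(\Gamma_r)\,\rho_r\ dr .
\]

\begin{proposition}\label{prop:convex}
We have $0\leq\langle\Gamma\rangle\leq1$, $\tr\langle\Gamma\rangle=\beta_\eta(\Sigma)$, and
\begin{equation}\label{eq:square}
\langle\Gamma^2\rangle=\langle\Gamma\rangle+O(1/R).
\end{equation}
Moreover, at $s=0$,
\[
\frac{d}{ds}\Psi_\eta(e^{sA})=\frac12\tr(A\langle\Gamma\rangle),\qquad
\frac{d^2}{ds^2}\Psi_\eta(e^{sA})=\frac14\big\langle\|[\Gamma,A]\|^2\big\rangle+O\Big(\frac{\|A\|^2}{R}\Big).
\]
The implied constants depend only on $d$.
\end{proposition}

\begin{proof}
Put $I_r=\int\Gamma_r\rho_r$, so that $0\leq I_r\leq1$. By Lemma \ref{lem:deriv},
\[
\frac{d}{dr}\Ent_\eta(e^{-2r})=-\tr I_r,\qquad \frac{d}{dr}I_r=-2I_r+2\int\Gamma_r^2\rho_r .
\]
Averaging over $r$ gives the formula for $\beta_\eta$ and \eqref{eq:square}. The same lemma gives the first derivative along $e^{sA}$, and shows that the second derivative equals
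\[
\tfrac12\tr(A^2\langle\Gamma\rangle)-\tfrac12\big\langle\tr(A\Gamma A\Gamma)\big\rangle .
\]
Replace $\langle\Gamma\rangle$ by $\langle\Gamma^2\rangle$ using \eqref{eq:square}, and note that
\[
\|[\Gamma,A]\|^2=2\tr(A^2\Gamma^2)-2\tr(A\Gamma A\Gamma).\qedhere
\]
\end{proof}

\head{Hodge metrics along Teichm\"uller disks.} Fix $x\in\cQ$ and $0<\epsilon\leq1$. For $z=s+ie^{-2t}$ in the upper half plane put $g_z=g_tu_s$, and identify the spaces $H$ along the orbit by parallel transport. Choose a complement of $\Hr$ in $H$ containing $\Re x$ and $\Im x$, and identify it with $\Ha$.

On $H=\Ha\oplus\Hr$, take the orthogonal sum of the Hodge norm of $g_zx$ and $\epsilon$ times the flat norm. On $\R^2$, take the norm $v\mapsto|g_zv|$. Let $|\cdot|_z$ be the tensor product norm on $V$, and let $\Sigma_z$ be the covariance of its standard Gaussian. The determinant of $\Sigma_z$ does not depend on $z$.

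Let $A_1$ and $A_2$ be the $|\cdot|_z$-symmetric operators that represent the derivatives of $\Sigma_z$ in two directions orthonormal for the hyperbolic metric. Let $\Pi_E$ denote the $|\cdot|_z$-orthogonal projection onto a subspace $E$.

\begin{proposition}\label{prop:hodge}
The map $z\mapsto\Sigma_z$ is harmonic, and $\|A_1\|,\|A_2\|\leq C$. There is a non-zero function $\varphi\geq0$ in $C_c(\cQ^1)$, depending only on $\cQ$, such that
\begin{equation}\label{eq:generate}
\varphi(g_zx)\,\|\Gamma\|^2\leq\|[\Gamma,A_1]\|^2+\|[\Gamma,A_2]\|^2+\|\Gamma\,\Pi_E\|^2
\end{equation}
for all $x$ and $z$, every $E$ admissible at $x$, and every $|\cdot|_z$-symmetric operator $\Gamma$.
\end{proposition}

\begin{proof}
The Hodge norm is given by the period map, which is a holomorphic map to a Siegel half space and hence harmonic. The norm $|g_z\cdot|$ is the genus one case of this. Siegel half spaces are totally geodesic in the space of Euclidean metrics. Tensor products, sums with a fixed metric, and inversion all send geodesics to geodesics. Thus $\Sigma_z$ is harmonic.

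Replacing $x$ by $g_zx$, we may assume that $z=i$. Up to isometry, the data $(V,A_1,A_2,E)$ do not depend on $\epsilon$ or on the chosen complement, because $\Lambda\supseteq\Hr$. Let $H_0\subseteq\Ha$ be the symplectic complement of the plane spanned by $\Re x$ and $\Im x$. The splitting
\[
V=\mathfrak{gl}_2\cdot x\ \oplus\ (H_0\oplus\Hr)\otimes\R^2
\]
is orthogonal for every $z$, so $A_1$ and $A_2$ preserve it. The space $E$ splits accordingly.

On the first summand, $|Yx|_z$ is proportional to $\|g_zYg_z^{-1}\|$. Hence $A_1$ and $A_2$ act there by the adjoint action of a basis of the symmetric traceless matrices, and they generate $\operatorname{ad}(\mathfrak{sl}_2)$. The part of $E$ in this summand is spanned by the identity and a nilpotent matrix. It therefore generates the summand under $A_1$ and $A_2$.

The part of $E$ in the second summand is $(\Lambda_0\oplus\Hr)\otimes e_1$, where $\Lambda_0$ is Lagrangian in $H_0$. Write $a\boxplus b$ for $a\otimes1+1\otimes b$. Up to a common universal factor, on this summand
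\[
A_1=a\boxplus b,\qquad A_2=Ja\boxplus \mathrm{j}b .
\]
Here $b$ is a reflection of $\R^2$ and $\mathrm j$ is a rotation by a right angle. On $H_0$, the operator $J$ is the Hodge star up to sign, and $a$ is symmetric and anticommutes with $J$. Both $a$ and $J$ vanish on $\Hr$. The form of $A_2$ expresses the holomorphy of the period map. The operator $a$ is the second fundamental form of the Hodge bundle, and its eigenvalues lie in $(-1,1)$ by Forni's bound; see \cite{For02} and \cite[Lemma 2.3]{FMZ14}. In particular, $\|A_1\|,\|A_2\|\leq C$.

Suppose that $a$ is invertible on $H_0$. For $m\geq1$,
\begin{align*}
[A_1,\ Ja^{2m-1}\boxplus \mathrm jb]&=-2\,(Ja^{2m}\boxplus \mathrm j),\\
[Ja^{2m}\boxplus \mathrm j,\ A_1]&=2\,(Ja^{2m+1}\boxplus \mathrm jb).
\end{align*}
So the Lie algebra generated by $A_1$ and $A_2$ contains $JP(a^2)\boxplus P(1)\mathrm j$ for every polynomial $P$ with $P(0)=0$. The eigenvalues of $a^2$ on $H_0$ lie in $(0,1)$, so it contains $J\otimes1$ and $1\otimes\mathrm j$. As $\Lambda_0+J\Lambda_0=H_0$, the space $E$ generates the second summand as well.

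If the right side of \eqref{eq:generate} vanishes, then $\ker\Gamma$ contains $E$ and is invariant under $A_1$ and $A_2$, so $\Gamma=0$. The right side is thus a positive definite quadratic form in $\Gamma$. By continuity and the compactness of the set of admissible subspaces, it is uniformly positive definite near any point where $a$ is invertible on $H_0$. A small multiple of a bump function near such a point serves as $\varphi$.

It remains to find such a point. Change the heights of a surface in $\TT$ so that all its cylinders have modulus one, and call the result $x$. Then $u_1$ acts on $x$ by the product of the Dehn twists along $\cP$. On $\Ha$ this product is a unipotent map fixing $p(\Lambda)$ pointwise. Its associated quadratic form is the sum of the squares of the periods along the lifted core curves, which is definite on $\Ha/p(\Lambda)$. In a symplectic basis adapted to $p(\Lambda)$, the period matrix of $\Ha$ at $g_zx$ therefore satisfies
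\[
\Omega(z+1)=\Omega(z)+M
\]
with $M$ invertible. The Schwarz--Pick lemma, applied to $v^T\Omega v$ for real $v$, shows that $\Omega(z)=O(\Im z)$ for $0\leq\Re z\leq1$ and $\Im z\geq1$. Hence $\Omega(z)-zM$, as a function of $e^{2\pi iz}$, has a removable singularity at zero. It follows that $\Omega'(z)\to M$ as $\Im z\to\infty$. Wherever $\Omega'(z)$ is invertible, $a$ is invertible on $H_0$ at $g_zx$.
\end{proof}

\head{Entropy gain in a chart.} Fix a smooth probability density $w$ supported in $[-1,2]$, with $w\geq1/2$ on $[0,1]$. For $T\geq1$ put
\[
z_s:=s+ie^{-2T},\qquad \mathcal Z:=[-1,2]+i\,[e^{-2T},1].
\]
We write $\langle\cdot\rangle_z$ for the average $\langle\cdot\rangle$ taken at $\Sigma_z$.

\begin{proposition}\label{prop:local}
Suppose that $x$ satisfies \eqref{eq:visit} for the function $\varphi$ of Proposition \ref{prop:hodge}. Let $E$ be admissible at $x$, let $\eta$ be a compactly supported probability measure on $V$, and put
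\[
\psi(z):=\Psi_\eta(\Sigma_z),\qquad \theta:=\sup_{z\in\mathcal Z}\tr\big(\Pi_E\langle\Gamma\rangle_z\big).
\]
Then $\psi$ is $C$-Lipschitz for the hyperbolic metric, and
\[
\int w(s)\,\psi(z_s)\,ds-\psi(i)\ \geq\ cT\beta_\eta(\Sigma_i)-C\big(T\theta+1+T^2/R\big).
\]
\end{proposition}

\begin{proof}
Since $0\leq\mathcal I\leq\Sigma^{-1}$ and $A_1,A_2$ are bounded, $\Ent_\eta(e^{-2r}\Sigma_z)$ is $C$-Lipschitz in $z$ for every $r$. So $\psi$ is $C$-Lipschitz, and $\beta_\eta(\Sigma_z)=\beta_\eta(\Sigma_i)+O(T/R)$ on $\mathcal Z$.

Because $\Sigma_z$ is harmonic, the hyperbolic Laplacian $\Delta\psi$ is the sum of the second derivatives of $\Psi_\eta$ along the geodesics with velocities $A_1$ and $A_2$. By Proposition \ref{prop:convex} and \eqref{eq:generate},
\[
4\Delta\psi(z)\geq\varphi(g_zx)\,\langle\|\Gamma\|^2\rangle_z-\langle\|\Gamma\,\Pi_E\|^2\rangle_z-C/R.
\]
Applying \eqref{eq:square} to both averages, we obtain
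\begin{equation}\label{eq:laplace}
4\Delta\psi(z)\geq\varphi(g_zx)\,\beta_\eta(\Sigma_i)-\theta-CT/R\qquad(z\in\mathcal Z).
\end{equation}

Put $G(t)=\int w(s)\psi(s+ie^{-2t})\,ds$. In the coordinates $(s,t)$ we have $\Delta=\frac14\partial_t^2+\frac12\partial_t+e^{-4t}\partial_s^2$. Integrating by parts in $s$ and using $|\partial_s\psi|\leq Ce^{2t}$,
\[
\tfrac14G''(t)+\tfrac12G'(t)=\int w(s)\,\Delta\psi(s+ie^{-2t})\,ds+O(e^{-2t}).
\]
Integrate over $t\in[0,T]$. Since $|G'|\leq C$ and $|G(0)-\psi(i)|\leq C$, the result follows from \eqref{eq:laplace} and \eqref{eq:visit}.
\end{proof}

\head{Entropy gain on the stratum.} Let $\cN$ be given by Theorem \ref{theo:emm}(1) for $\varphi$, enlarged to contain the surfaces with non-generic automorphisms. It is convenient to thicken our measures in the radial direction. Let $\nu_t$ be the law of $e^\xi g_tx$, where $x$ has law $\tau_{\TT_j}$ and $\xi$ is an independent standard Gaussian. We omit $j$ from the notation. Horocycle invariance gives
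\begin{equation}\label{eq:push}
(g_{z_s})_*\nu_t=\nu_{t+T}\qquad\text{for every }s.
\end{equation}

In a small convex chart $O$, the measure $\nu_t$ is a sum of measures supported on \textit{sheets} $E_\omega\cap O$. By Lemma \ref{lem:twist}, each $E_\omega$ is admissible at the points of its sheet. The density on a sheet is a constant times a smooth positive function of the area, and this function does not depend on $j$, $t$, or $\omega$.

Fix $0<\delta<1$. Since $\tau_\TT(\cN)=0$, some compact subset of $\cQ^1\setminus\cN$ has $\tau_{\TT_j}$-measure at least $1-\delta/3$ for all large $j$. By Theorem \ref{theo:emm}(2) and horocycle invariance, there is a compact set $K\subseteq\cQ\setminus\cN$ such that
\begin{equation}\label{eq:tight}
\nu_t(K)\geq1-\delta\qquad\text{for all }t\geq0\text{ and all large }j.
\end{equation}
We only consider such $j$ from now on. All estimates below are uniform in $j$ and $t$.

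Given $\epsilon$, $R$, and a probability measure $\nu$ on $\cQ$, define
\begin{gather*}
f_\nu(x,r):=\min\{-\log\nu(U(x,e^{-r})),\ (d+1)R\},\\
F_\nu(x):=\frac1R\int_0^Rf_\nu(x,r)\,dr,\qquad D(\nu):=\frac{dR}{2}-\int F_\nu\,d\nu .
\end{gather*}
The truncation is what controls the cusp. Since $0\leq f_\nu\leq(d+1)R$, shifting $r$ by $b$ changes the average $F_\nu(x)$ by at most $(d+1)|b|$. As $g_{z_s}$ is $e^{CT}$-bi-Lipschitz, it follows that
\begin{equation}\label{eq:crude}
|F_{\nu_{t+T}}(g_{z_s}x)-F_{\nu_t}(x)|\leq CT\qquad\text{for all }x\in\cQ,\ s\in[-1,2].
\end{equation}

\begin{proposition}\label{prop:global}
There exist $T$ and $\epsilon$, depending on $\delta$ and $K$, such that for all large $R$ and all $t\geq0$,
\[
D(\nu_{t+T})\leq(1-cT/R)\,D(\nu_t)+C\delta T .
\]
\end{proposition}

\begin{proof}
We choose $T$, then $\epsilon$, then a cover of $K$, and finally $R$. Constants $C_K$ depend on $K$ but on none of these later choices. Constants $C'$ may depend on everything except $R$, $j$, and $t$. Terms $o(1)$ tend to zero as $R\to\infty$ with the other choices fixed.

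Fix a compact neighborhood $K'\subseteq\cQ\setminus\cN$ of $K$. Let $T$ be large enough that \eqref{eq:visit} holds on $K$. We will also require $T\geq C_K/\delta$.

\smallskip
\textit{Step 1: comparison of norms.} For $x\in K$, choose the complements of $\Hr$ used to define $|\cdot|_z$ to be uniformly transverse to $\Hr$. Write $v=v'+v''$, with $v'\in\Ha\otimes\R^2$ and $v''\in\Hr\otimes\R^2$. If $\epsilon$ is small enough in terms of $K$ and $T$, then $\epsilon\|g_zv'\|_{g_zx}\leq\|pg_zv\|_{g_zx}$ for all $z\in\mathcal Z$. Hence $\|g_zv\|_{g_zx,\epsilon}$ is comparable, up to an absolute factor, to $\epsilon\|g_zv''\|_{g_zx}+\|pg_zv\|_{g_zx}$. By the compactness of $K'$,
\begin{equation}\label{eq:norms}
C_K^{-1}|v|_z\leq\|g_zv\|_{g_zx,\epsilon}\leq C_K|v|_z\qquad\text{if }x\in K,\ z\in\mathcal Z,\ g_zx\in K'.
\end{equation}

\smallskip
\textit{Step 2: localization.} Cover $K$ by finitely many small convex charts $O_k$, each containing a point $x_k\in K$. Using small cubes in a fixed finite atlas, we may take the multiplicity of the cover to be at most $C_K$. In $O_k$ we use the norms $|\cdot|_z$ attached to $x_k$. We take the charts so small that, for all $z\in\mathcal Z$:
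\begin{enumerate}
\item[(a)] $g_zO_k$ lies in a chart, and the norms $\|g_z\cdot\|_{g_zy,\epsilon}$ with $y\in O_k$ agree up to a factor of two;
\item[(b)] if $g_zx_k\notin K'$, then $g_zO_k$ is disjoint from $K$.
\end{enumerate}
Since admissibility is a closed condition, we may also arrange the following.
\begin{enumerate}
\item[(c)] There are finitely many subspaces $E_{k,l}$ admissible at $x_k$ such that every subspace admissible at a point of $O_k$ is within angle $\sqrt\delta$ of one of them, simultaneously for all the norms $|\cdot|_z$ with $z\in\mathcal Z$.
\end{enumerate}

Choose smooth functions $\chi_k\geq0$, compactly supported in $O_k$, with $\sum\chi_k\leq1$ everywhere and $\sum\chi_k=1$ on $K$. Put $\eta_k=\chi_k\nu_t$, and let $M_k$ be its mass. Pieces of mass zero are ignored. Write
\[
\psi_k(z):=\Psi_{\eta_k/M_k}(\Sigma_z),\qquad \beta_k:=\beta_{\eta_k/M_k}(\Sigma_i).
\]

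\smallskip
\textit{Step 3: the gain in each chart.} We claim that
\begin{equation}\label{eq:gain}
M_k\Big(\int w(s)\psi_k(z_s)\,ds-\psi_k(i)\Big)\geq M_k\,(cT\beta_k-C\delta T-C)-o(1).
\end{equation}
Sort the sheets according to (c), and write accordingly $\eta_k=\sum_l\eta_{k,l}$, with masses $M_{k,l}$.

Let $\rho_\omega$ be the density of $\eta_k$ on the sheet $E_\omega$. A smooth compactly supported function $\chi_k\geq0$ satisfies $|\nabla\chi_k|^2\leq C'\chi_k$. By the description of the densities of $\nu_t$,
\[
\sum_\omega\int_{E_\omega}\frac{|\nabla\rho_\omega|^2}{\rho_\omega}\leq C'\nu_t(O_k)\leq C',
\]
where the gradients are taken along the sheets.

Let $z\in\mathcal Z$ and let $e\in E_{k,l}$ be a $|\cdot|_z$-unit vector. For each sheet of $\eta_{k,l}$ write $e=e_\omega+e_\omega'$, with $e_\omega\in E_\omega$ and $|e'_\omega|_z\leq\sqrt\delta$. Smooth with covariance $e^{-2r}\Sigma_z$. By convexity, the Fisher information in the direction $e$ is at most the sum of those of the sheets. On each sheet it is at most twice the information in the direction $e_\omega$ plus twice that in the direction $e'_\omega$. The first does not increase under smoothing. The second is at most $e^{2r}\delta$ times the mass of the sheet. Multiplying by $e^{-2r}$ and averaging over $r$, we find that the quantity $\theta$ of Proposition \ref{prop:local}, for $\eta_{k,l}/M_{k,l}$ and $E_{k,l}$, satisfies
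\[
M_{k,l}\,\theta\leq C\delta M_{k,l}+C'/R .
\]
That proposition now gives the analogue of \eqref{eq:gain} for each $\eta_{k,l}$.

To add these inequalities, consider
\[
\Ent_{\eta_k/M_k}(\Sigma)-\sum_l\frac{M_{k,l}}{M_k}\Ent_{\eta_{k,l}/M_{k,l}}(\Sigma).
\]
This is the mutual information between the label $l$ and the noisy position. It lies in $[0,C']$, and it does not increase with $\Sigma$, by the data processing inequality. Since $e^{-CT}\Sigma_i\leq\Sigma_z\leq e^{CT}\Sigma_i$ on $\mathcal Z$, its averages over scales at $\Sigma_z$ and at $\Sigma_i$ differ by $O(C'T/R)$. Its contribution to $\beta_k$ is $O(C'/R)$. This proves \eqref{eq:gain}.

\smallskip
\textit{Step 4: balls and Gaussians.} Put $b_k=-\frac12\log\det\Sigma_z-\log M_k$, which does not depend on $z$. We claim that, if $z\in\mathcal Z$ and $g_zx_k\in K'$, then
\begin{equation}\label{eq:compare}
\int F_{(g_z)_*\nu_t}(g_zy)\,d\eta_k(y)=M_k\Big(\psi_k(z)+\frac{dR}2+b_k\Big)+O\big(C_K\nu_t(O_k)\big)+o(1).
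\end{equation}
Let $\sigma$ be the restriction of $\nu_t$ to $O_k$, and let $\mathsf B_z$ be the unit ball of $|\cdot|_z$. By (a) and \eqref{eq:norms}, there is $r_0\leq C'$ such that, for $r\geq r_0$ and $y\in\operatorname{supp}\chi_k$,
\[
y+e^{-r-C_K}\mathsf B_z\ \subseteq\ g_z^{-1}U(g_zy,e^{-r})\ \subseteq\ y+e^{-r+C_K}\mathsf B_z\ \subseteq\ O_k .
\]
Covering $O_k$ by small balls shows that, for $r,u\geq0$,
\begin{equation}\label{eq:cover}
\sigma\{y : \sigma(y+e^{-r}\mathsf B_z)<e^{-dr-u}\}\leq C'e^{-u}.
\end{equation}
By \eqref{eq:cover}, the scales $r\leq r_0$ contribute $o(1)$. By the shift property of truncated averages, we may then replace $g_z^{-1}U(g_zy,e^{-r})$ by $y+e^{-r}\mathsf B_z$ at a cost of $O(C_KM_k)+o(1)$. By \eqref{eq:cover} again, removing the truncation costs $o(1)$. Now apply Lemma \ref{lem:balls} to the balls $e^{-r}\mathsf B_z$ and average over $r$. This proves \eqref{eq:compare}.

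\smallskip
\textit{Step 5: summation.} By \eqref{eq:push},
\[
D(\nu_t)-D(\nu_{t+T})=\iint w(s)\big(F_{\nu_{t+T}}(g_{z_s}y)-F_{\nu_t}(y)\big)\,ds\,d\nu_t(y).
\]
Split $\nu_t$ into the measures $\eta_k$ and a remainder of mass at most $\delta$. By \eqref{eq:crude}, the remainder contributes $O(\delta T)$.

Call a pair $(k,s)$ bad if $g_{z_s}x_k\notin K'$. By (b), the total weight of the bad pairs, with respect to $M_k\,w(s)\,ds$, is at most $\nu_{t+T}(\cQ\setminus K)\leq\delta$. For these pairs, both the integrand above and $\psi_k(z_s)-\psi_k(i)$ are $O(T)$. For the other pairs we apply \eqref{eq:compare} at $z_s$ and at $i$. Since $\sum\nu_t(O_k)\leq C_K$, inequality \eqref{eq:gain} yields
\begin{equation}\label{eq:sum}
D(\nu_t)-D(\nu_{t+T})\geq cT\sum_kM_k\beta_k-C\delta T-C_K-o(1).
\end{equation}

Entropy increases with the covariance, and is at least that of the Gaussian alone. Therefore
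\[
\psi_k(i)\geq\Ent_{\eta_k/M_k}(\Sigma_i)-R\beta_k\geq\tfrac12\log\det\Sigma_i-R\beta_k,
\]
and so $\psi_k(i)+b_k\geq-R\beta_k$. Using $F_{\nu_t}\geq0$, $\sum M_k\geq1-\delta$, and \eqref{eq:compare} at $z=i$, we get
\[
\sum_kM_k\beta_k\geq D(\nu_t)/R-C\delta-o(1).
\]
Substituting into \eqref{eq:sum} and using $T\geq C_K/\delta$ completes the proof.
\end{proof}

\head{From large dimension to equidistribution.}

\begin{proof}[Proof of Theorem \ref{theo:flat}]
Let $\phi$ be a function in $C_c^\infty(\cQ^1\setminus\cN)$ minus its mean. Since $\cN$ is closed and $\mu_\cQ$-null, it is enough to show that $\int\phi\,d\nu_{t_j}\to0$. Take $\delta$ with $\sqrt\delta<\kappa/12$, where $\kappa$ is as in Theorem \ref{theo:mixing}. Let $K$, $T$, and $\epsilon$ be as above, and fix a large $R$. Constants $C'$ may now also depend on $\phi$.

We always have $D\leq dR/2$. Iterating Proposition \ref{prop:global} shows that $\nu:=\nu_{t_j}$ satisfies $D(\nu)\leq C\delta R$ for all large $j$. That is,
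\[
\frac1R\int_0^R\!\!\int\big(dr-f_\nu(x,r)\big)\,d\nu(x)\,dr\leq C\delta R .
\]
A covering argument on $K$, together with \eqref{eq:tight}, gives
\[
\int(f_\nu(x,r)-dr)_+\,d\nu(x)\leq C'+(d+1)\delta R\qquad(0\leq r\leq R).
\]
Hence, for $R$ large, some $r\in[R/2,R]$ satisfies $\int(dr-f_\nu(x,r))_+\,d\nu\leq C\delta R$. By Markov's inequality, the set
\[
K_1:=\big\{x\in K : \nu(U(x,e^{-r}))\leq e^{-dr+\sqrt\delta R}\big\}
\]
has $\nu$-measure at least $1-C\sqrt\delta$.

Let $\phi_r$ be the average of $\phi\circ u_s$ over $0\leq s\leq e^{r/3}$. Then $\int\phi\,d\nu=\int\phi_r\,d\nu$. The function $\phi_r$ is $C'e^{2r/3}$-Lipschitz, and Theorem \ref{theo:mixing} gives $\int\phi_r^2\,d\mu_\cQ\leq C'e^{-\kappa r/3}$.

Choose a maximal $e^{-r}$-separated subset of $Y:=\{x\in K_1:|\phi_r(x)|>\delta\}$. For $R$ large, the balls of radius $e^{-r}/2$ around its points are disjoint and lie in $\{|\phi_r|>\delta/2\}$. Each has measure at least $e^{-dr}/C'$ for the radial thickening of $\mu_\cQ$. By Chebyshev's inequality there are at most $C'e^{dr-\kappa r/3}$ such points. The balls of radius $e^{-r}$ around them cover $Y$, so
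\[
\nu(Y)\leq C'e^{-\kappa R/6+\sqrt\delta R}\leq\delta
\]
if $R$ was chosen large enough. Thus $|\int\phi\,d\nu|\leq\delta+C\sqrt\delta\,\|\phi\|_\infty$ for all large $j$. Letting $\delta\to0$ proves the theorem.
\end{proof}

\section{Equidistribution of hyperbolic twist tori and level sets}

\textit{Gluing ideal polygons.} We build the map $\cX$ using the shearing construction of Thurston \cite{Thu98} and Bonahon \cite{Bon96}. We work with marked surfaces. The construction commutes with changes of marking.

Let $q\in\Qper$, and consider the ribbon graph of one of its pairs of pants. To a vertex $v$ of valence $m$ associate a regular ideal $m$-gon, once-punctured if $v$ is a puncture. Label its spikes by the horizontal prongs at $v$, in cyclic order. Each side has a midpoint, its point of symmetry. The midpoints of the two sides of a spike lie on a horocyclic arc centered at the tip, whose length $\kappa_v$ depends only on the type of $v$. The parallel arc at depth $y$ in the spike has length $\kappa_ve^{-y}$.

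An edge $e$ of the graph joins two prongs. Glue the left sides of the two corresponding spikes so that each midpoint lies at depth $|e|$ along the other spike. Every side is glued exactly once. The spikes spiral around the faces of the graph, and the metric completion adds one closed geodesic for each face. Its length is the sum of the shears around the face, which is the perimeter. We thus obtain the hyperbolic pair of pants with the prescribed boundary lengths.

The horocyclic arcs identify each boundary geodesic isometrically with the corresponding core curve of $q$. Glue the hyperbolic pairs of pants according to these identifications, and call the result $X(q)$. Let $\lambda(q)$ be the horizontal foliation of $q$, viewed as a measured lamination, and put $\cX(q)=(X(q),\lambda(q))$. For $q\in\TT(\bL,\bh)$, the curves of $\cP$ have lengths $\bL$ on $X(q)$, and $\lambda(q)=\sum h_i\gamma_i$ has length one. Twisting a cylinder changes the corresponding Fenchel--Nielsen twist by the same amount. This is part (1) of Proposition \ref{prop:transfer}.

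\head{Holonomy.} A \textit{ray} of $q$ is an infinite horizontal path that starts at a prong and takes the sharpest right turn at each singularity it meets. By construction, each spike of $X(q)$ follows the ray of its prong. A \textit{gate} of a vertical segment $I$ is a passage of a ray through $I$. Its \textit{depth} $y$ is the length travelled by the ray up to that passage. Its \textit{weight} is $\kappa_ve^{-y}$, where $v$ is the starting point of the ray.

Consider a closed path on $q$ made of finitely many horizontal and vertical segments, avoiding the singularities, with corners in the interiors of the cylinders. It corresponds to a closed path on $X(q)$ in the same homotopy class. A horizontal segment becomes a segment of the same length in a geodesic of $\cP$. A vertical segment $I$ becomes a union of horocyclic arcs, one for each gate, whose lengths are the weights. Gates at different points of $I$ are crossed in the order of these points.

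Carry along this path a unit vector tangent to the sides of the spikes. The holonomy of the path in $\mathrm{PSL}(2,\R)$ is then an ordered product. A horizontal segment of signed length $\ell$ contributes $\operatorname{diag}(e^{\ell/2},e^{-\ell/2})$. A gate contributes a unipotent matrix whose off-diagonal entry is plus or minus its weight, and which is upper or lower triangular according to the direction of the ray. A final half turn appears if the flat holonomy of the path is $-1$. The product converges because the weights are summable.

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
It remains to define $\cX$ on $\Qmin$ and prove (2). By Theorem \ref{theo:flat}, $\Qper$ is dense in $\cQ^1$. It is therefore enough to show that $\cX(q_j)$ converges whenever $q_j\in\Qper$ converge to a point $q\in\Qmin$. Indeed, interlacing sequences shows that the limit depends only on $q$, and a diagonal argument shows that the resulting extension is continuous at $q$. The horizontal foliation depends continuously on the differential, so we only need to consider $X(q_j)$.

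Represent a given closed curve on $q$ by horizontal and vertical segments that avoid the singularities and whose endpoints do not lie on horizontal separatrices. Subdivide so that each vertical segment $I$ is the middle of an embedded rectangle without singularities. On $q_j$ choose paths of the same form converging to this one, with endpoints in the interiors of the cylinders. Let $I_j$ be the segment corresponding to $I$.

Between two passages through $I_j$, a ray travels at least the width of the rectangle. There are finitely many rays. So the gates of $I_j$ of depth greater than $y_0$ have total weight $O(e^{-y_0})$, uniformly in $j$. Deleting them changes the holonomy by $O(e^{-y_0})$.

Since $q$ has no horizontal saddle connections, the initial segments of length $y_0$ of its separatrices are disjoint and meet no further singularities. They cross $I$ in finitely many distinct interior points. Take $y_0$ different from all the depths at which separatrices cross $I$. For large $j$, the gates of $I_j$ of depth at most $y_0$ then correspond to these crossings, in the same order and with converging depths. Hence the truncated products converge as $j\to\infty$. Letting $y_0\to\infty$, so do the full products.

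The length of every closed curve on $X(q_j)$ therefore converges. The lengths of a filling family of curves are bounded, so $X(q_j)$ stays in a compact subset of Teichm\"uller space. Since lengths determine the marked surface, $X(q_j)$ converges.
\end{proof}

\head{Level sets of arbitrary multi-curves.} We use Bers's theorem for surfaces with boundary: a hyperbolic surface of fixed topological type, with boundary lengths at most $L\geq1$, has a pants decomposition with all lengths $O(L)$. See \cite[Chapter 5]{Bus92} and \cite[\S2]{AH21}.

\begin{proof}[Proof of Theorem \ref{theo:main}]
Up to the stabilizer of $\gamma$, there are finitely many pants decompositions $\cP$ extending $\gamma$. By Bers's theorem, the quotient of the level set of $L\cdot\bL$ is covered by the corresponding Fenchel--Nielsen regions
\[
0\leq\tau_i\leq\ell_{\gamma_i}\quad(i\leq N),\qquad \ell_{\gamma_i}\leq CL\quad(i>k).
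\]
Each region is a union of twist tori and has mass $O(L^{2N-k})$. On the other hand, by Mirzakhani's formulas, the total mass of the quotient is a polynomial of degree $2N-k$ in the prescribed lengths, with non-negative coefficients; see \cite[\S3]{AH21}. It is therefore at least $cL^{2N-k}$. With constants that are locally uniform in $\bL$, we obtain
\begin{equation}\label{eq:dominate}
\widehat\nu_{\gamma,\ba}^{L\cdot\bL}\leq C\sum_\cP\int_{(0,C]^{N-k}}\widehat\nu_{\cP,(\ba,0)}^{L\cdot(\bL,\bL')}\,d\bL'.
\end{equation}
By Theorem \ref{theo:pants} and dominated convergence, the right side converges, without loss of mass, to a finite sum of multiples of measures $\cX_*\mu_\cQ$. So every limit point of the left side is a probability measure dominated by this sum.

If $\bL$ is degenerate, so is every $(\bL,\bL')$, and the limit points are singular with respect to $\Mir$.

Suppose that $\bL$ is not degenerate. Then $(\bL,\bL')$ is not degenerate for almost every $\bL'$. Here we use $N\geq2$, which excludes a pair of pants bounded by a puncture and by both sides of one curve. Thus every limit point is at most a constant times $\Mir$. It is also invariant under the earthquake flow, which is continuous and acts on the level set by translating the twist coordinates. Since $\Mir$ is ergodic \cite{Mir08a}, the limit point is $\Mir/b_{g,n}$. The same argument applies along sequences $L_j\cdot\bL_j$ with $L_j\to\infty$ and $\bL_j\to\bL$, which gives the local uniformity.
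\end{proof}

\head{Pairs of pants with one puncture.}

\begin{proof}[Proof of Theorem \ref{theo:cusps}]
The vector $(1,\dots,1)$ is degenerate exactly when some pair of pants contains exactly one puncture. By Theorem \ref{theo:pants}, it remains to show that in this case the projection of $\cX_*\mu_\cQ$ to $\cM_{g,n}$ is not the expected measure. We compare the masses of the set $\mathcal S_\epsilon\subseteq\cM_{g,n}$ of surfaces with two distinct simple closed geodesics of length at most $2\epsilon$.

By \cite[Proposition 3.6]{Mir08b}, $B(X)$ is at most a constant times the product of the reciprocals of the lengths of the short geodesics of $X$. By Bers's theorem and the collar lemma, $\mathcal S_\epsilon$ is covered by finitely many regions of the form $0\leq\tau_i\leq\ell_i\leq C$, with $\ell_1,\ell_2\leq2\epsilon$, in which every short geodesic is a coordinate curve. Integrating in these coordinates gives
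\[
\int_{\mathcal S_\epsilon}B(X)\,d\widehat\mu_{\mathrm{wp}}(X)=O(\epsilon^2).
\]

Now let $\alpha$ and $\alpha'$ be the curves bounding a pair of pants of $\cP$ with exactly one puncture. They are distinct because $N\geq2$. On the flat twist torus the puncture is a regular point, and the cylinders of $\alpha$ and $\alpha'$ meet along a closed leaf through it. Rotate a surface of the torus so that these cylinders are vertical. They persist, with a common holonomy vector, on a small neighborhood $O\subseteq\cQ^1$ of the rotated surface. Let $O_\epsilon\subseteq O$ be the set where the horizontal component of this vector has absolute value less than $\epsilon^{3/2}$. Then $\mu_\cQ(O_\epsilon)\geq c\epsilon^{3/2}$.

Put $e^t=\epsilon^{-1/2}$ and let $q\in g_tO_\epsilon\cap\Qper$. Represent $\alpha$ by a vertical segment $I$ in the middle of its cylinder, followed by a horizontal segment of length less than $\epsilon$. A horizontal leaf travels at least $c\epsilon^{-1/2}$ between $I$ and the boundary of the cylinder. So the gates of $I$ have depth at least $c\epsilon^{-1/2}$, and consecutive gates on a ray differ in depth by at least this amount. The corresponding path on $X(q)$ has length at most
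\[
\epsilon+C\exp(-c\epsilon^{-1/2})\leq2\epsilon
\]
for small $\epsilon$. The same holds for $\alpha'$. By density and continuity, these length bounds extend to $g_tO_\epsilon\cap\Qmin$.

Since $g_t$ preserves $\mu_\cQ$, the limit measure gives $\mathcal S_\epsilon$ mass at least $c\epsilon^{3/2}$. For small $\epsilon$ this is incompatible with the bound $O(\epsilon^2)$.
\end{proof}

\end{document}
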